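\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lm}{Lemma}
\newtheorem{tm}{Theorem}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}
\title{A Finiteness Theorem for Tautological Relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{\bf Introduction}

Let $\Mb_{g,n}$ be the moduli stack of stable pointed complex curves. The
tautological group $RH^k(\Mb_{g,n})\subset H^{2k}(\Mb_{g,n},\Q)$ is spanned
by boundary strata decorated with $\kappa$ and $\psi$ classes. A linear
dependence among these classes is a {\em relation} of codimension $k$.
A relation can be pulled back along a forgetful map, or inserted at one vertex
of a decorated boundary stratum and pushed forward. Sums of relations
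obtained in these ways from smaller moduli spaces will be called
{\em induced}.

In genus 0 and 1, the $\kappa$ and $\psi$ classes are boundary classes, and
only two further relations are needed. The first is the WDVV relation on
$\Mb_{0,4}$ [K]. The second is Getzler's relation in codimension 2 on
$\Mb_{1,4}$ [G], which Pandharipande realized as a rational equivalence [P].
That these suffice in genus 1 is a theorem of Petersen [Pe1]. In arbitrary
genus, codimensions 1 and 2 are treated in [AC] and [Po]. Pixton's relations
[PPZ] were expected to be a complete list, but a relation outside their span
has recently been found on $\Mb_{2,14}$ [CKPPPS]. It is therefore natural to
ask where, without any conjecture, a new relation can occur.

The following answer is proven here. For $g\geq 2$ and $k\geq 1$, every
relation of codimension $k$ on $\Mb_{g,n}$ is induced unless
$$ n\leq 2k \quad\text{and}\quad g\leq 3k(k+1). $$
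Similar bounds hold in genus 0 and 1. Hence {\em finitely many relations
generate all relations of codimension at most $k$, for all $g$ and $n$
simultaneously}. On the extreme line $n=2k$, a new relation can occur only for
$$ k=g+1,\qquad n=2g+2, $$
and it is then unique up to scale and induced relations. For $g=1$, these are
the values of $k$ and $n$ in Getzler's relation. For $n>2k$, we obtain a full
resolution of $RH^k(\Mb_{g,n})$ by tautological groups of smaller spaces.

For the entire cohomology, finiteness results follow from weight arguments.
Canning, Larson, and Payne show that $H^j(\Mb_{g,n})$ is generated from
finitely many moduli spaces for each $j$ [CLP]; see [J] for the open moduli
spaces. Such arguments do not pass directly to the tautological subspace.
They express a relation through classes on deeper strata, and these classes
need not be tautological.

The difficulty is overcome by working with sheaves over $\Mb_g$. Although
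$\Mb_{g,n}$ may have non-tautological cohomology, the fibers of
$\Mb_{g,n}\to\Mb_g$ are built from powers of curves, and their monodromy
invariant classes are governed by classical invariant theory. We show in
Section \ref{mor} that every homomorphism between the perverse cohomology
sheaves of such maps lifts to a morphism which preserves tautological classes.
In particular, the decomposition theorem is compatible with the tautological
ring. This extends to stable curves the compatibility found for rational tails
in [PTY] and for genus 2 curves of compact type in [Pe2]. The construction of
morphisms stratum by stratum follows the pattern of [CH] and [dCM]. A weight
estimate then provides a contracting homotopy on perverse cohomology, and the
homotopy can be lifted. Large genus is handled separately by Harer stability
and the injectivity of Euler classes, an idea used by Pikaart [Pi].

The results locate the generators but do not list them. In particular, they do
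not decide whether the Faber--Zagier relations are complete. They are proven
in cohomology, not in Chow. The genus bound is probably not optimal: the first
Faber--Zagier relation shows only that it cannot be lower than $3k-1$.

\section{\bf Two operations}
\label{ops}

For a stable graph $\Gamma$, let $\Mb_\Gamma=\prod_v\Mb_{g(v),n(v)}$, and let
$\xi_\Gamma$ be the gluing map. The tautological ring $RH^*(\Mb_\Gamma)$ is the
tensor product of the tautological rings of the factors. Tautological classes
are preserved by products, and by pull-back and push-forward along gluing and
forgetful maps [GP, Appendix A].

Let $S^*_{g,n}$ be the vector space with basis the isomorphism classes of
pairs $[\Gamma,\theta]$, where $\theta$ is a monomial in the $\kappa$ and
$\psi$ classes at the vertices of $\Gamma$. The codimension of
$[\Gamma,\theta]$ is $|E(\Gamma)|+\deg\theta$. A relation is an element of the
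kernel of
$$ q:S^k_{g,n}\to RH^k(\Mb_{g,n}),\qquad
q[\Gamma,\theta]=\xi_{\Gamma*}\theta. $$
Gluing push-forward and forgetful pull-back lift to the spaces $S^*$; see
Appendix A. The induced relations are spanned by:
\begin{enumerate}
\item[(i)] the pull-backs of relations on $\Mb_{g,n-1}$, along any of the
forgetful maps,
\item[(ii)] the elements $\xi_{\Gamma*}(\bigotimes_v x_v)$, where $\Gamma$ has
at least one edge and some $x_v$ is a relation.
\end{enumerate}
Let $N^k_{g,n}$ be the space of relations modulo induced relations. By the
K\"unneth formula, $\xi_{\Gamma*}x$ is induced whenever $\Gamma$ has an edge
and $x$ vanishes in $H^*(\Mb_\Gamma)$.

Fix $g$ and $k\geq1$. Let $r=3$, $1$, $0$ for $g=0$, $g=1$, $g\geq2$
respectively. Set
$$ B=\Mb_{g,r},\qquad B^\circ=M_{g,r},\qquad b=\dim B,\qquad n=r+m. $$
The first $r$ markings are never forgotten. The others are labelled
$1,\ldots,m$. For $I\subset\{1,\ldots,m\}$, let $\Mb_I$ be the moduli space
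with the first $r$ markings and those in $I$. Define
\begin{equation}
\label{TT}
T_j=\bigoplus_{I,\Gamma}\Big(RH^{k-e}(\Mb_\Gamma)\otimes
\det\Q^{E(\Gamma)}\Big)^{\Aut\Gamma}.
\end{equation}
The sum is over subsets $I$ and stable graphs $\Gamma$ for $\Mb_I$ with $e$
edges, where $e+m-|I|=j$. The differential $\partial:T_j\to T_{j-1}$ has two
parts, taken with Koszul signs. The first contracts an edge and pushes forward,
as in the weight spectral sequence of $\Mb_I$ ([D], [GK]). The second adds a
marking $i\notin I$ at a vertex, pulls back, and sums over the vertices. We
have $T_0=RH^k(\Mb_{g,n})$.

\begin{lm}
\label{new}
If $m>k$, there is a surjection $H_1(T_\bullet)\to N^k_{g,n}$.
\end{lm}

\pf Replace $RH^*$ by $S^*$ in (\ref{TT}) to obtain spaces
$\widetilde T_j$, with maps $\partial$ and surjections
$\widetilde T_j\to T_j$. If $y\in\widetilde T_1$ lifts a cycle, then
$\partial y$ is a relation. Another choice of lift changes $\partial y$ by an
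induced relation. By Appendix A, $\partial\partial z$ is induced for all
$z\in\widetilde T_2$. We obtain a map $H_1(T_\bullet)\to N^k_{g,n}$.

For surjectivity, it suffices to show that
$\partial:\widetilde T_1\to S^k_{g,n}$ is onto. The image contains all
decorated graphs with an edge. Let $\theta$ be a monomial of degree $k$ on the
graph without edges. Since $m>k$, some $\psi_i$ with $1\leq i\leq m$ does not
occur in $\theta$. By (\ref{pull}), $\theta-\pi_i^*\theta$ is a combination of
graphs with an edge and of monomials with fewer $\kappa$ factors. Induction on
the number of $\kappa$ factors finishes the proof. \epf

\section{\bf Fibers}
\label{fib}

Let $F$ be the fiber of $\Mb_{h,\nu+c}\to\Mb_{h,\nu}$ over a nonsingular
pointed curve $C$. It is a nonsingular projective variety with a birational map
to $C^c$.

\begin{lm}
\label{inv}
The monodromy action of $\pi_1(M_{h,\nu})$ on $H^*(F)$ is semisimple. Every
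invariant class is the restriction of a tautological class on
$\Mb_{h,\nu+c}$.
\end{lm}

\pf Let $U\subset F$ be the locus where all markings are distinct points of
$C$. The images of $H^i(F)$ and $H^i(C^c)$ in $H^i(U)$ both equal $W_iH^i(U)$,
and the kernel of $H^i(F)\to H^i(U)$ is spanned by push-forwards from the
boundary divisors $D$ of $F$ [D]. We therefore have an equivariant surjection
$$ H^*(C^c)\oplus\bigoplus_D H^{*-2}(D)\longrightarrow H^*(F). $$
Each $D$ is the product of a genus 0 moduli space and a fiber with smaller $c$.
By induction on $c$, the monodromy factors through an algebraic representation
of $Sp_{2h}$, in which its image is Zariski dense. The action is thus
semisimple, and the map above is onto on invariants.

Invariant classes on $D$ are restrictions of tautological classes by induction
and [K], and so are their push-forwards. By the first fundamental theorem for
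$Sp_{2h}$ [W], the invariants in $H^*(C^c)$ are generated by the diagonals and
by the point classes of the factors. A diagonal pulls back to a sum of boundary
divisors on $F$. The point class of $C$ is a multiple of the restriction of
$\psi_{\nu+1}$ from $\Mb_{h,\nu+1}$, which has degree $2h-2+\nu>0$. \epf

\section{\bf Tautological morphisms}
\label{mor}

We work in the constructible derived category of $B$ with $\Q$-coefficients.
Perverse cohomology is denoted by $\pH^a$. The decomposition theorem and the
theory of weights are used as in [BBD, \S\S5--6]; weights are defined after
spreading out and extending scalars to $\Q_\ell$. All maps to $B$ below are
representable, so statements about weights may be checked on \'etale charts.
Tate twists are omitted in this section.

Let $\Gamma$ be a stable graph of genus $g$ carrying the first $r$ markings
and any number of others. Let $f_\Gamma:\Mb_\Gamma\to B$ be the map which glues
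and then forgets the other markings. A {\em basic complex} is a finite direct
sum of complexes $Rf_{\Gamma*}\Q[2c]$. The perverse cohomology sheaves of a
basic complex $K$ are semisimple. The hypercohomology $H^*(B,K)$ is a sum of
groups $H^*(\Mb_\Gamma)$, and so has a tautological subspace.

A morphism of basic complexes is {\em tautological} if it preserves these
subspaces. Sums and compositions of tautological morphisms are tautological.
Examples are the pull-back and Gysin morphisms of gluing and forgetful maps,
and multiplication by a tautological class. We will show that there are enough
such morphisms to realize every homomorphism of perverse cohomology.

Let $Z\subset B$ be the locally closed stratum of curves with dual graph
$\Lambda$. For a semisimple perverse sheaf $P$, let $P_Z$ be the sum of the
simple constituents whose support has its generic point in $Z$. Then
$P=\bigoplus_ZP_Z$, and all homomorphisms respect this decomposition. A graph
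$\Delta$ {\em lies over} $Z$ if its open stratum maps to $Z$, that is, if
$\Delta$ stabilizes to $\Lambda$. A basic complex lies over $Z$ if all its
graphs do.

\begin{lm}
\label{supp}
For every basic complex $K$, there are basic complexes $K^+$ and $K^-$ lying
over $Z$, and tautological morphisms
$$ K^-\stackrel{\gamma}{\longrightarrow}K
\stackrel{\rho}{\longrightarrow}K^+, $$
such that, for all $a$, $\gamma$ is surjective and $\rho$ is injective on
$\pH^a(\ \cdot\ )_Z$.
\end{lm}

\pf We may take $K=Rf_{\Gamma*}\Q$. The preimage $f_\Gamma^{-1}(Z)$ is a union
of strata of $\Mb_\Gamma$. Let $\Delta$ run through their graphs, let
$K^+=\bigoplus_\Delta Rf_{\Delta*}\Q$, and let $\rho$ be the restriction.
Remove $\overline Z\setminus Z$ from $B$, so that the inclusion $i$ of $Z$
becomes closed. By the decomposition theorem, $\pH^a(K)_Z$ injects into
$\pH^a(i^*K)$. It is pure of weight $a$.

On stalks, $i^*K\to K^+$ is the pull-back $H^t(Y)\to H^t(\widetilde Y)$ along
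a surjection from a nonsingular projective scheme $\widetilde Y$ to a fiber $Y$
of $f_\Gamma$. The kernel is $W_{t-1}H^t(Y)$ [D, 8.2.5], and the cokernel has
weight $t$. The cone of $i^*K\to K^+$ therefore has weights $\leq0$. The kernel
of $\pH^a(i^*K)\to\pH^a(K^+)$ is a quotient of $\pH^{a-1}$ of the cone, and so
has weights $<a$. It meets $\pH^a(K)_Z$ trivially.

Since $\Mb_\Gamma$ and the $\Mb_\Delta$ are nonsingular and proper over $B$,
the Verdier dual of $\rho$ is, up to shift, the sum $\gamma$ of the Gysin
morphisms. The second assertion follows. \epf

\begin{lm}
\label{gen}
Let $K$ and $K'$ be basic complexes lying over $Z$. Every collection of
homomorphisms $\pH^a(K)_Z\to\pH^a(K')_Z$, $a\in\mathbb Z$, is induced by a
tautological morphism $K\to K'$.
\end{lm}

\pf We may take $K=Rf_{\Delta*}\Q$ and $K'=Rf_{\Delta'*}\Q[2c]$. There are
product decompositions
$$ \Mb_\Delta=Y\times\prod_{v\in V(\Lambda)}\Mb_{g(v),n(v)+c_v},\qquad
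\Mb_{\Delta'}=Y'\times\prod_{v\in V(\Lambda)}\Mb_{g(v),n(v)+c'_v}, $$
where $Y$ and $Y'$ are the products of genus 0 spaces for the vertices
contracted by stabilization. The maps to $B$ factor through the evident maps
$p$ and $p'$ to $\Mb_\Lambda$. Both $p$ and $p'$ are smooth over the interior
$M_\Lambda$. The given homomorphisms thus amount to a graded homomorphism of
local systems on $Z$.

The map $\iota:M_\Lambda\to Z$ is a Galois cover with group $\Aut\Lambda$, so
$$ \operatorname{Hom}(\iota_*L,\iota_*L')=
\bigoplus_{\alpha\in\Aut\Lambda}\operatorname{Hom}(\alpha_*L,L'). $$
Replacing $p$ by $\alpha p$ does not change $f_\Delta$. It is therefore enough
to realize a graded homomorphism $R^*p_*\Q\to R^{*+2c}p'_*\Q$ over $M_\Lambda$.
By Poincar\'e duality, this is a monodromy invariant class on the product
$F\times F'$ of the fibers of $p$ and $p'$.

Consider the space
$$ X=Y\times Y'\times\prod_{v\in V(\Lambda)}\Mb_{g(v),n(v)+c_v+c'_v}, $$
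with its maps $s:X\to\Mb_\Delta$ and $s':X\to\Mb_{\Delta'}$ over $\Mb_\Lambda$.
The fiber of $X$ maps birationally to $F\times F'$, so push-forward from its
cohomology is onto. By Lemma \ref{inv}, applied to each factor, the given
invariant class is the push-forward of the restriction of a tautological class
$w$ on $X$. The morphism $s'_*\circ(w\cup\,\cdot\,)\circ s^*$ is tautological
and has the required effect. \epf

Now let $K$ and $K'$ be arbitrary basic complexes, and let homomorphisms
$\phi_a:\pH^a(K)\to\pH^a(K')$ be given. Fix a stratum $Z$. By Lemma \ref{supp}
and semisimplicity, the $Z$-components of the $\phi_a$ factor as
$$ \pH^a(K)_Z\stackrel{\rho}{\longrightarrow}\pH^a(K^+)_Z\longrightarrow
\pH^a(K'^-)_Z\stackrel{\gamma}{\longrightarrow}\pH^a(K')_Z. $$
Lemma \ref{gen} realizes the middle arrows. We obtain a tautological morphism
$K\to K'$ which agrees with $\phi$ on the $Z$-components. It factors through a
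complex supported on $\overline Z$, so it vanishes on the components of strata
not contained in $\overline Z$. Treating the strata in order of decreasing
dimension, and subtracting at each step, we realize all of $\phi$.

For $K=K'$, the tautological endomorphisms form an algebra which surjects onto
$\prod_a\operatorname{End}\pH^a(K)$. The kernel is nilpotent, so complete sets
of orthogonal idempotents lift. We have proven the following result.

\begin{tm}
\label{lift}
Every graded homomorphism between the perverse cohomology of two basic
complexes is induced by a tautological morphism. In particular, for
$f:\Mb_{g,n}\to B$, the complex $Rf_*\Q$ is a direct sum of shifted simple
perverse sheaves in such a way that all the projectors preserve
$RH^*(\Mb_{g,n})$.
\end{tm}

\section{\bf Weights}
\label{wt}

The complex $T_\bullet$ has a version in sheaves. With the same indexing as in
(\ref{TT}), let
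$$ K_j=\bigoplus_{I,\Gamma}\Big(Rf_{\Gamma*}\Q(-e)[-2e]\otimes
\det\Q^{E(\Gamma)}\Big)^{\Aut\Gamma}. $$
Each $K_j$ is pure of weight 0, and is cut out of a basic complex by a
tautological projector. Gysin and pull-back morphisms define tautological
differentials $\partial:K_j\to K_{j-1}$. The complex $T_\bullet$ is the
tautological part of $H^{2k}(B,K_\bullet)$.

Let $u_I:M_I\to\Mb_I$ and $u:B^\circ\to B$ be the inclusions of the interiors.
Let $f_I:\Mb_I\to B$ and $\varphi_I:M_I\to B^\circ$ be the forgetful maps.
Using functorial resolutions, the complexes $R\varphi_{I*}\Q$ form a
commutative cube indexed by the subsets $I$. Let $\mathcal T$ be its total
complex, with the term for $I$ shifted by $[m-|I|]$. The maps $\varphi_I$ are
fiber bundles, so the cohomology sheaves of $\mathcal T$ are local systems.

\begin{lm}
\label{conf}
The local systems $\mathcal H^i(\mathcal T)$ have weights $\geq m$.
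\end{lm}

\pf The fiber of $\varphi_I$ is the configuration space of $I$ in the curve
$C^\circ$ with the first $r$ markings removed. We use the Leray spectral
sequence of its inclusion in $(C^\circ)^I$, computed by Totaro [T]. The
$E_2$-term is
$$ \bigoplus_{\text{partitions of }I}\ \ \bigotimes_{\text{blocks }\beta}
H^*(C^\circ)\otimes G_\beta, $$
where $G_\beta$ is the top cohomology of the configuration space of $\beta$ in
the affine line. It has degree $|\beta|-1$ and weight $2|\beta|-2$. The spectral
sequence comes from a truncation filtration, which is functorial in $I$.
Enlarging $I$ adds singleton blocks decorated by $1\in H^0(C^\circ)$.

The cube of $E_2$-terms is thus a direct sum of cubes, one for each decorated
partition of a subset with no singleton decorated by 1. Such a cube is acyclic
unless the subset is all of $\{1,\ldots,m\}$. The stalk of $\mathcal T$ is
therefore computed by a spectral sequence which starts from the decorated
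partitions of $\{1,\ldots,m\}$ with no singleton decorated by 1. In such a
partition, every block $\beta$ has weight at least $|\beta|$. \epf

Suppose $r=0$, and let $V=H^1(C)$. In the proof, weight exactly $m$ occurs
when each block is either a singleton decorated by $V$ or a pair decorated
by 1. The differential sends the generator for a pair to the class of the
diagonal. Only the component $\omega\in V\otimes V$ of the diagonal survives.
Hence $\mathrm{gr}^W_m\mathcal H^{m-j}(\mathcal T)$ is the $j^{th}$ homology of
the Koszul complex
\begin{equation}
\label{kos}
\cdots\to\bigoplus_{\text{two disjoint pairs}}V^{\otimes(m-4)}\to
\bigoplus_{\text{pairs}}V^{\otimes(m-2)}\to V^{\otimes m},
\end{equation}
whose differential inserts $\omega$ at a pair.

\begin{lm}
\label{exact}
The complex of perverse sheaves $\pH^a(K_\bullet)$ is exact for $a<m+b$. For
$a=m+b$, its $j^{th}$ homology is the intermediate extension of
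$\mathrm{gr}^W_m\mathcal H^{m-j}(\mathcal T)[b]$.
\end{lm}

\pf Since $u\varphi_I=f_Iu_I$, the complex $Ru_*\mathcal T$ is the total complex
of the cube $Rf_{I*}Ru_{I*}\Q$. The boundary of $\Mb_I$ has normal crossings.
So $R^eu_{I*}\Q$ is the push-forward of $\det\Q^{E(\Gamma)}(-e)$ from the
disjoint union of the stacks $\Mb_\Gamma/\Aut\Gamma$ with $e$ edges.

Filter each $Ru_{I*}\Q$ by truncation, and filter the total complex by
$e+m-|I|$. The graded pieces are the $K_j[j]$. The connecting morphisms are the
differentials $\partial$. Indeed, for fixed $I$ they are the Gysin morphisms.
In the directions of the cube they are the stated pull-backs, since a boundary
divisor pulls back to a reduced divisor under a forgetful map.

We obtain a spectral sequence of perverse sheaves in which $\pH^a(K_j)$
contributes to $\pH^{a-j}(Ru_*\mathcal T)$. The term $\pH^a(K_j)$ is pure of
weight $a$, and every differential after the first changes $a$. Consequently,
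$$ H_j\big(\pH^a(K_\bullet)\big)=\mathrm{gr}^W_a\ \pH^{a-j}(Ru_*\mathcal T)
=\mathrm{gr}^W_a\ Ru_*\big(\mathcal H^{a-b-j}(\mathcal T)[b]\big). $$
The second equality holds because $u$ is an affine open immersion, so $Ru_*$ is
exact on perverse sheaves. If $L$ is a pure local system of weight $w$, then
$Ru_*L[b]$ has weights $\geq w+b$, and its part of weight $w+b$ is the
intermediate extension [BBD, 5.3]. Lemma \ref{conf} gives the result. \epf

\section{\bf Many markings}
\label{many}

Assume $m\geq 2k$, and let $a_0=2k+b$. A perverse sheaf on $B$ has no
cohomology in degrees below $-b$. Only the perverse degrees $a\leq a_0$
therefore contribute to $H^{2k}(B,K_j)$, and there is a map
$$ H^{2k}(B,K_j)\longrightarrow A_j=H^{-b}\big(B,\pH^{a_0}(K_j)\big). $$
The space $A_j$ consists of the monodromy invariants of the local system
$\mathcal H^{2k}(K_j)$ on $B^\circ$, and the map is restriction to a general
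fiber. By Lemma \ref{inv}, it is surjective on $T_j$. We have an exact sequence
of complexes
$$ 0\to T'_\bullet\to T_\bullet\to A_\bullet\to0, $$
where $T'_j$ is the space of tautological classes in the image of
$H^{2k}(B,{}^p\tau_{<a_0}K_j)$.

The complex $T'_\bullet$ is exact. For $a<a_0$, the complex $\pH^a(K_\bullet)$
is exact by Lemma \ref{exact} and has semisimple terms, so it admits a
contracting homotopy. By Theorem \ref{lift}, these homotopies are induced by
tautological morphisms $\eta:K_j\to K_{j+1}$. The endomorphism
$$ \epsilon=\partial\eta+\eta\partial $$
of $K_j$ is the identity on $\pH^a$ for all $a<a_0$. Both $\eta$ and $\epsilon$
preserve tautological classes and the perverse filtration. Hence $\epsilon$
acts unipotently on $T'_j$. It preserves the cycles, and so is bijective on
them. Every cycle in $T'_j$ is thus of the form
$\epsilon z=\partial(\eta z)$ for a cycle $z\in T'_j$.

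It follows that $H_j(T_\bullet)=H_j(A_\bullet)$. By semisimplicity, the latter
is $H^{-b}$ of the $j^{th}$ homology of $\pH^{a_0}(K_\bullet)$. If $m>2k$, it
vanishes by Lemma \ref{exact}.

Suppose finally that $g\geq2$ and $m=n=2k$. By Lemma \ref{exact},
$H_j(A_\bullet)$ is the homology of the $Sp_{2g}$-invariant part of
(\ref{kos}). Let $\mathrm{Mat}_m$ be the vector space with basis the perfect
matchings of $m$ points. Inserting $\omega$ at each pair maps $\mathrm{Mat}_m$
onto the invariants of $V^{\otimes m}$. Let $\mathrm{Pf}_m$ be the kernel. By
the second fundamental theorem [W], $\mathrm{Pf}_m$ is spanned by the products
of the Pfaffian on $2g+2$ of the points with a matching of the others.

If the invariants in (\ref{kos}) are replaced by the spaces $\mathrm{Mat}$, the
complex becomes exact: each perfect matching of the $m$ points contributes the
augmented chain complex of a simplex. The long exact sequence gives
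$H_0(A_\bullet)=0$ and
$$ H_1(A_\bullet)=\mathrm{Pf}_m\Big/\sum_{\text{pairs}}\mathrm{Pf}_{m-2}. $$
This quotient is spanned by the Pfaffian if $m=2g+2$, and is zero otherwise.

\begin{tm}
\label{res}
If $n>2k+r$, the complex
$$ \cdots\to T_2\to T_1\to RH^k(\Mb_{g,n})\to0 $$
is exact. If $g\geq2$ and $n=2k$, then $H_0(T_\bullet)=0$, and $H_1(T_\bullet)$
has dimension $1$ for $k=g+1$ and vanishes for all other $k$.
\end{tm}

By taking Euler characteristics, the dimensions of $RH^k(\Mb_{g,n})$ for all
$n$ are computed recursively from the groups $RH^{k'}(\Mb_{g',n'})$ with
$k'\leq k$, $g'\leq g$, and boundedly many markings, together with their
symmetric group actions.

\section{\bf Large genus}
\label{big}

We use one consequence of the stable cohomology of the moduli space of curves
([MW], [L], in the range proven in [B]):
\begin{enumerate}
\item[$(*)$] If $h\geq3k+1$, the $\kappa$ and $\psi$ classes satisfy no
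polynomial relation of degree at most $k$ in $H^*(M_{h,\nu},\Q)$.
\end{enumerate}

The {\em type} of a vertex is the pair (genus, valence), with legs counted in
the valence. Types are ordered lexicographically. Let $x\in S^k_{g,n}$ be a
nonzero relation, and let $(h,\nu)$ be the largest type of a vertex in any term
of $x$. Assume $h\geq3k+1$. We will show that the terms of $x$ which contain a
vertex of type $(h,\nu)$ add up to an induced relation.

A {\em star} is a stable graph $\Sigma$ together with a vertex $v$ of type
$(h,\nu)$ which meets every edge. Let $[\Gamma,\theta]$ be a term of $x$, and
let $v'$ be a vertex of $\Gamma$ of type $(h,\nu)$. Contracting all edges which
do not meet $v'$ produces a star. An isomorphism of this star with $\Sigma$
exhibits $[\Gamma,\theta]$ as the gluing of an element of
$$ \Q[\kappa,\psi]_v\otimes\bigotimes_{w\neq v}S^*_{g(w),n(w)}. $$
Let $x_\Sigma$ be the sum of these elements over all terms of $x$, with their
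coefficients, and over all choices of $v'$ and of the isomorphism. Let $\mu$ be
the operator which multiplies a decorated graph by its number of vertices of
type $(h,\nu)$. Then
\begin{equation}
\label{star}
\mu x=\sum_{\Sigma}\frac{1}{|\Aut(\Sigma,v)|}\ \xi_{\Sigma*}x_\Sigma.
\end{equation}

We restrict $q(x)$ to the open subset
$$ U=M_{h,\nu}\times\prod_{w\neq v}\Mb_{g(w),n(w)}\ \subset\ \Mb_\Sigma. $$
The restriction of $\xi_{\Gamma*}\theta$ is a sum over graphs $\Theta$ with
contractions to both $\Gamma$ and $\Sigma$, in which every edge survives in at
least one of the two [GP, Appendix A]. A graph $\Theta$ contributes on $U$ only
if no edge is contracted to $v$. Then $v$ is a vertex of $\Theta$.

Consider the image of $v$ in $\Gamma$. If an edge at $v$ were contracted, this
image would have genus greater than $h$, or genus $h$ and, by stability, valence
greater than $\nu$. Both are excluded. So all edges of $\Sigma$ survive in
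$\Gamma$, and $\Theta=\Gamma$. The contributions are exactly those defining
$x_\Sigma$, each multiplied by the same excess class:
\begin{equation}
\label{euler}
0=q(x)|_U=x_\Sigma\cdot\prod_{\text{edges of }\Sigma}(-\psi-\psi').
\end{equation}

Equation (\ref{euler}) has degree $k$. By $(*)$, it holds in the polynomial
ring in the $\kappa$ and $\psi$ classes at $v$ with coefficients in
$H^*(\prod_{w\neq v}\Mb_{g(w),n(w)})$. Each factor $\psi+\psi'$ is monic in a
variable at $v$, and so is not a zero divisor. Hence the coefficient in
$x_\Sigma$ of every monomial at $v$ vanishes in cohomology. If $v$ is the only
vertex, $x_\Sigma=0$. Otherwise $\xi_{\Sigma*}x_\Sigma$ is induced. By
(\ref{star}), $\mu x$ is an induced relation.

The argument applies again to $\mu x$. Thus $\mu^ix$ is induced for all
$i\geq1$. The projection onto the terms containing a vertex of type $(h,\nu)$ is
a polynomial in $\mu$ without constant term, and the claim follows.

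After finitely many subtractions, $x$ is congruent modulo induced relations to
a relation in which all vertices have genus at most $3k$. A graph with at most
$k$ edges and such vertices has genus at most $3k(k+1)$. Therefore
$N^k_{g,n}=0$ for $g>3k(k+1)$. Lemma \ref{new} and Theorem \ref{res} bound the
number of markings. Induction on the dimension of the moduli space now yields
the main result.

\begin{tm}
\label{main}
Let $k\geq1$. Every relation of codimension $k$ on $\Mb_{g,n}$ is induced unless
$g\leq3k(k+1)$ and $n\leq2k+r$, where $r=3,1,0$ for $g=0$, $g=1$, $g\geq2$. For
$g\geq2$, the space $N^k_{g,2k}$ vanishes unless $k=g+1$, when it has dimension
at most $1$.

In particular, the relations of codimension at most $k$ on all the spaces
$\Mb_{g,n}$ are generated, by forgetful pull-back and gluing, from a finite set
of relations.
\end{tm}

A system of relations closed under the two operations is thus complete in
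codimension at most $k$, for all $g$ and $n$, as soon as it is complete on the
finitely many spaces of Theorem \ref{main}. In each codimension, Pixton's system
needs only finitely many corrections.

\section*{Appendix A \ \ Formulas for decorated graphs}

Gluing push-forward is defined on $S^*$ by substituting decorated graphs for
the vertices of a graph. This operation is associative.

Let $\theta$ be a monomial at a single vertex, and let $i$ be a new marking. Let
$\theta^i$ be obtained from $\theta$ by the substitution
$\kappa_a\mapsto\kappa_a-\psi_i^a$. For a leg $t$ of the vertex, let
$\delta_{ti}(\theta)$ be the graph with $t$ and $i$ on a trivalent rational
vertex and with $\theta$ on the other vertex, where $\psi_t$ is read at the
node. The forgetful pull-back is
\begin{equation}
\label{pull}
\pi_i^*\theta=\theta^i-\sum_{\psi_t\mid\theta}\delta_{ti}(\theta/\psi_t).
\end{equation}
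For a general decorated graph, $\pi_i^*$ is the sum over the vertices of
(\ref{pull}). By construction, it commutes with gluing.

Two pull-backs do not commute exactly. In the expansion of
$\pi_j^*\pi_i^*\theta$, the terms
$$ \theta^{ij},\quad
\delta_{ij}\Big(\frac{\theta^i-\theta}{\psi_i}\Big),\quad
\sum_t\Big(\delta_{tj}\Big(\frac{\theta^i}{\psi_t}\Big)
+\delta_{ti}\Big(\frac{\theta^j}{\psi_t}\Big)
+\delta_{tij}\Big(\frac{\theta}{\psi_t}\Big)\Big),\quad
\sum_{t\neq t'}\delta_{ti}\delta_{t'j}\Big(\frac{\theta}{\psi_t\psi_{t'}}\Big) $$
are symmetric in $i$ and $j$. Here $\delta_{tij}$ has $t,i,j$ on one rational
vertex, and quotients which are not polynomials are omitted. What remains is
$$ (\pi_j^*\pi_i^*-\pi_i^*\pi_j^*)\theta=\sum_{\psi_t^2\mid\theta}
\big(\delta_{(ti)j}-\delta_{(tj)i}\big)(\theta/\psi_t^2), $$
where $\delta_{(ti)j}$ has a chain of two trivalent rational vertices with $t$
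and $i$ on the outer one. Each summand is the gluing of the WDVV relation on
$\Mb_{0,4}$, and so is induced. The same follows for all decorated graphs.

These three facts show that $\partial\partial z$ is induced for every
$z\in\widetilde T_2$, as used in Lemma \ref{new}.

\end{document}
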